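\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Long-time tails for driven lattice gases]{Long-time tails for driven lattice gases in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider lattice gases on $\Z^d$, $d\ge3$, with finite range rates and Bernoulli invariant measures, such as the asymmetric simple exclusion process. These systems are known to be diffusive. Mode-coupling theory predicts that the correlation function of their total current decays like $t^{-d/2}$, with an amplitude determined by the curvature of the flux and by the Green--Kubo diffusion matrix. We prove this prediction, pointwise in time, at every density and for any strength of the asymmetry. The proof shows that the evolved current is asymptotic to a quadratic correlation field of the density. It also gives the sharp rate of relaxation to equilibrium in $\mathbb L^2$ and a local limit theorem for the second class particle.
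\end{abstract}

\maketitle

\section{Introduction}

The simulations of Alder and Wainwright \cite{AW} revealed that the time correlations entering Green--Kubo formulas decay like $t^{-d/2}$, and not exponentially. These \emph{long-time tails} are attributed to the overlap of a current with products of two hydrodynamic modes, which relax slowly \cite{EHL,PR}. For a lattice gas driven by an external field, the prediction is due to van Beijeren, Kutner and Spohn \cite{BKS}; see also \cite{Sp}. In dimensions $d\le2$ the tail is not integrable and the gas should be superdiffusive. In dimensions $d\ge3$ the decay should be exactly $t^{-d/2}$, with an explicit amplitude.

The tail can be computed when the generator preserves the space of quadratic functions. This is the case for harmonic crystals with conservative noise \cite{BBO}. For a chain of this type, Bernardin, Gon\c calves, Jara and Simon \cite{BGJS}, building on \cite{BGJ}, regard the current as the value on the diagonal of a \emph{correlation field}, the tensor square of a conserved field. At relative distances of order $\sqrt t$, this field obeys a closed heat equation in the relative position. The L\'evy generator that they obtain for the energy is read off from this equation on the diagonal.

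In a driven lattice gas no such closure holds: the generator couples polynomials of all degrees, and the coupling changes the diffusion matrix by an amount of order one. The superdiffusive part of the prediction has been studied in depth, see \cite{LQSY,Y,BS} and the recent works \cite{CMT,M}. For asymmetric exclusion in $d\ge3$, the diffusion matrix was constructed in \cite{EMY,LY,LOV}, and the density fluctuations were shown to be Gaussian in \cite{CLO}. For general rates, Quastel and Valk\'o \cite{QV} proved that the diffusivity is bounded. These results in $d\ge3$ concern Laplace transforms or diffusive scaling limits, and they give no rate of decay for the current correlations. Sharp asymptotics in time are known for reversible dynamics, and for the variance of an evolved local function, which is governed by a single mode \cite{JLQY,GY}.

Our aim is to show that the description by a correlation field remains asymptotically exact without closure and without reversibility. To our knowledge, this gives the first proof of the $t^{-d/2}$ tail for a driven lattice gas. We treat one conserved quantity. Fluids with conserved momentum are not covered.

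\subsection*{Current correlations}
Consider for instance the exclusion process at density $\rho$, with an irreducible finite range jump law of mean $\mathbf m\neq0$. Let $\chi=\rho(1-\rho)$, let $\mathbf K(t)$ be the truncated correlation matrix of the total current, and let $D$ be the diffusion matrix. We prove that
\begin{equation}\label{intro}
\lim_{t\to\infty}t^{d/2}\,\mathbf K(t)=\frac{2\chi^2\;\mathbf m\otimes\mathbf m}{(8\pi)^{d/2}\sqrt{\det D}} .
\end{equation}
The matrix $D$ is not that of the symmetric part of the dynamics: it contains the time integral of $\mathbf K$ itself. We also prove that the second class particle satisfies a local limit theorem. In $d=3$ its covariance is $2Dt$ minus an explicit term of order $\sqrt t$, up to $o(\sqrt t)$.

\subsection*{A sketch of the proof}
We expand an evolved observable $P_tf$ in products of centered occupation variables, and we rescale the coefficients diffusively. We prove tightness of the rescaled coefficients and characterize their limit points.

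We test against correlation fields which, like the quadratic field of \cite{BGJS}, vary on the scale $\sqrt t$ in the relative positions. Here fields of every degree are needed. After adding a local corrector to each factor, they satisfy a closed heat equation up to a small error. The correctors come from a fluctuation--dissipation equation as in \cite{LY,LOV}, which we prove for general rates by transience estimates in the spirit of \cite{SVY}.

The main difficulty is that the tail is much smaller than the errors in a diffusive limit theorem. We therefore normalize $P_tf$ by its own size, which is not known in advance, and we prove tightness \emph{relative to this size}. We use an exponential weight on the scale $\sqrt t$, as in \cite{JLQY}. To control the asymmetric part of the generator, we take the weight of a finite set to be a small power of a sum of exponentials. Such a weight hardly changes when one point splits into several. Limit points are then multiples of the heat kernel. The multiple is fixed by an exact conservation law, namely the invariance of $\partial_\rho^2\int P_tf\,d\nu_\rho$. If $P_tf$ decayed too slowly the multiple would be zero, contradicting the normalization. This use of compactness is modelled on \cite{AL}.

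Section \ref{s2} contains the model and the results. The closed equation is derived in Section \ref{s3}, tightness is proved in Section \ref{s4}, and the limit is identified in Section \ref{s5}. Appendices \ref{aA} and \ref{aB} contain the transience estimates and the fluctuation--dissipation equation.

\section{Preliminaries}\label{s2}

\subsection{The model}
Let $d\ge3$. Distances and diameters refer to the supremum norm $|\cdot|$. On $\{0,1\}^{\Z^d}$ we consider the Markov process $\eta(t)$ with semigroup $P_t$ and generator
\[
Lf(\eta)=\sum_{\{x,y\}}c_{x,y}(\eta)\,\big(f(\eta^{x,y})-f(\eta)\big),\qquad c_{x,y}=c_{y,x}\ge0,
\]
where $\eta^{x,y}$ is obtained by exchanging $\eta_x$ and $\eta_y$. Let $\tau_z$ be the shift of functions, $\tau_z\eta_x=\eta_{x+z}$. We assume:
\begin{enumerate}
\item[(A1)] The rates are local functions, $c_{x+z,y+z}=\tau_zc_{x,y}$, and $c_{0,z}=0$ for $|z|$ large.
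\item[(A2)] The Bernoulli product measures $\nu_\varrho$, $0<\varrho<1$, are invariant.
\item[(A3)] The group $\Z^d$ is generated by those $z$ for which $c_{0,z}(\eta)+c_{0,z}(\eta^{0,z})>0$ whenever $\eta_0\ne\eta_z$.
\end{enumerate}
The exclusion process with jump law $p$ has $c_{0,z}=p(z)\eta_0(1-\eta_z)+p(-z)\eta_z(1-\eta_0)$. It satisfies these assumptions if the support of $p$ is finite and generates $\Z^d$.

We fix $\rho\in(0,1)$, set $\chi=\rho(1-\rho)$, and start the process from $\nu_\rho$. For a local function $f$ let $\tilde f(\varrho)=\int f\,d\nu_\varrho$. The derivatives $\tilde f',\tilde f'',\tilde f^{(n)}$ are always evaluated at $\rho$. By (A2), the adjoint $L^*$ in $\mathbb L^2(\nu_\rho)$ has rates $c_{x,y}(\eta^{x,y})$, and it satisfies (A1)--(A3). Define
\[
j=\tfrac12\sum_zz\,c_{0,z}\,(\eta_0-\eta_z),\qquad J=\tilde j,\qquad v=J',\qquad
D^0=\tfrac1{4\chi}\sum_zz\otimes z\int c_{0,z}\,(\eta_0-\eta_z)^2d\nu_\rho .
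\]
The current $j^*$ of the adjoint process has mean $-J$.

\subsection{Two spaces of coefficients}
Let $\mc P$ be the family of nonempty finite subsets of $\Z^d$. Put $\xi_x=(\eta_x-\rho)/\sqrt\chi$ and $\xi_B=\prod_{x\in B}\xi_x$. We identify a function $f$, modulo constants, with its coefficients $f[B]=\int f\xi_B\,d\nu_\rho$, $B\in\mc P$. The cardinality $|B|$ is called the \emph{degree}. Disjoint unions are written $AE=A\cup E$ and $Ax=A\cup\{x\}$.

Let $\mc H_0=\ell^2(\mc P)$. Let $\mc H_1$ be the space of translation invariant functions on $\mc P$ which are square summable over translation classes. With $\bar f[B]=\sum_xf[B+x]$, we have
\[
\la f,g\ra_0=\Cov(f,g),\qquad \la\bar f,\bar g\ra_1=\sum_{B\in\mc P} f[B]\,\bar g[B]=\sum_x\Cov(\tau_xf,g).
\]
We treat the spaces $\mc H_\iota$, $\iota\in\{0,1\}$, together and usually omit the index. \emph{When $\iota=1$, the sums over tuples of sets and sites which define norms and bilinear forms are taken modulo simultaneous translations.} Finite support is also understood modulo translations.

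A triple $(A,E',E)$ is \emph{admissible} if $E,E'\in\mc P$, $\diam(E\cup E')\le R$, and $A$ is a finite, possibly empty, set disjoint from $E\cup E'$. Here $R$ is the constant of the next lemma.

\begin{lemma}\label{kernel}
There are $R<\infty$ and a translation invariant kernel $\ell$ on $\mc P\times\mc P$, vanishing when $\diam(E\cup E')>R$, such that
\begin{equation}\label{form}
\la g,Lf\ra=\sum_{(A,E',E)\ \mathrm{admissible}}\ell(E',E)\,g[AE']\,f[AE].
\end{equation}
Moreover $\ell(E,\{y\})=(L\xi_y)[E]$, $\ell(\{y\},E)=(L^*\xi_y)[E]$, and
\begin{equation}\label{sumrule}
\sum_y\ell(E,\{y\})=\sum_y\ell(\{y\},E)=0,\qquad E\in\mc P.
\end{equation}
\end{lemma}

\begin{proof}
Let $T_{E',E}$ send $\xi_{AE}$ to $\xi_{AE'}$ when $A$ is disjoint from $E\cup E'$, and send the other $\xi_B$ to $0$. For one site, these four operators form a basis of the $2\times2$ matrices. By tensorization, each term of $L$ is a combination of operators $T_{E',E}$ with $E,E'$ in a box of fixed size. Since each term kills constants, $E=\emptyset$ does not occur. After summing the terms, the coefficient of $T_{\emptyset,E}$ is $\int L\xi_E\,d\nu_\rho=0$. This gives \eqref{form} for $\iota=0$, and the two formulas for $\ell$.

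Each coefficient of $Lf$ is a finite combination of coefficients of $f$. Hence $L$ acts on all functions on $\mc P$ and commutes with $f\mapsto\bar f$, and \eqref{form} holds for $\iota=1$. Finally, \eqref{sumrule} follows from
\begin{equation}\label{continuity}
L\eta_y=\tfrac12\sum_z(\tau_{y-z}-\tau_y)\big(c_{0,z}\,(\eta_0-\eta_z)\big)
\end{equation}
and its analogue for $L^*$.
\end{proof}

Set $k(z)=\ell(\{0\},\{z\})$. By \eqref{continuity}, $\sum_yy\,\ell(E,\{y\})=\chi^{-1/2}\bar j[E]$. Also $k(z)+k(-z)=\int c_{0,z}(\xi_0-\xi_z)^2d\nu_\rho$ for $z\ne0$, because $\int L(\xi_0\xi_z)\,d\nu_\rho=0$. Therefore
\begin{equation}\label{moments}
\sum_zk(z)=0,\qquad\sum_zz\,k(z)=v,\qquad\tfrac12\sum_zz\otimes z\;k(z)=D^0 .
\end{equation}
Let $\mc F\subset\mc H_1$ be the space of finitely supported functions which vanish on singletons. Each of them equals $\bar r$ for a local function $r$ containing only degrees $\ge2$, and we use the same letter for both. By \eqref{sumrule}, $L$ and $L^*$ preserve $\mc F$. We define $w,w^*\in\mc F^d$ by
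\[
w[E]=\sum_yy\,\ell(E,\{y\}),\qquad w^*[E]=\sum_yy\,\ell(\{y\},E),\qquad|E|\ge2 .
\]
They are the parts of degree $\ge2$ of $\chi^{-1/2}\bar j$ and $\chi^{-1/2}\bar j^*$.

Next let
\[
\mc E_z(f)=\sum_{(A,x):\;x,\,x+z\notin A}\big(f[Ax]-f[A(x+z)]\big)^2,\qquad\mc E=\sum_{a=1}^d\mc E_{e_a}.
\]
These forms do not couple different degrees. A transposition of two sites joined by a path of $l$ steps is a product of $2l-1$ transpositions along the path. Telescoping gives, with some $c_0>0$,
\begin{equation}\label{coer}
\mc E_z(f)\le C|z|^2\mc E(f),\qquad-\la f,Lf\ra\ge c_0\,\mc E(f).
\end{equation}
For the second bound with $\iota=0$, use $-\la f,Lf\ra=\frac12\sum\int c_{x,y}\,(f(\eta^{x,y})-f)^2d\nu_\rho$ and paths with the steps given by (A3). For $\iota=1$, apply this case to $\sum_{|x|\le N}\tau_xf$, divide by the volume and let $N\to\infty$.

Define
\[
r_t(B)=\max_{x\in B}|x+vt|\quad\text{if }\iota=0,\qquad r_t(B)=\diam B\quad\text{if }\iota=1.
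\]
We call $f$ \emph{rapid} if $\|e^{Mr_0}f\|<\infty$ for every $M$. Since $|B|\le(2r_0(B)+1)^d$, the operator $L$ is continuous for this family of norms, and \eqref{form} and \eqref{coer} extend to rapid functions by truncation.

For a local $f$, write $f_t=P_tf$ if $\iota=0$ and $f_t=\overline{P_tf}$ if $\iota=1$. Let $\delta_x(f)$ be the largest change of $f$ caused by a flip at $x$. By \cite[Theorem I.3.9]{Li}, $\delta(P_tf)\le e^{t\Lambda}\delta(f)$ for a bounded nonnegative matrix $\Lambda$ of finite range. We also have $\sum_{B\ni x}f[B]^2\le\delta_x(f)^2$ and $\bar f[B]^2\le C\sum_x\exp(\max_{y\in B}|y+x|)f[B+x]^2$. So $f_t$ is rapid, locally uniformly in $t$. The same holds for $Lf$ and $L^2f$ in place of $f$. Hence $\partial_tf_t=Lf_t$ in all these norms.

Finally, Taylor's formula for $\tilde f$ gives the case $t=0$ of
\begin{equation}\label{charge}
\sum_{|B|=n}f_t[B]=\frac{\chi^{n/2}}{n!}\,\tilde f^{(n)},\qquad n\ge1,\ t\ge0,
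\end{equation}
where the sum is over classes if $\iota=1$. By (A2), $\sum_{|B|=n}(Lg)[B]=0$ for local $g$, and by continuity for rapid $g$. This proves \eqref{charge} for all $t$.

\subsection{Correlation functions}
For local functions $f,g$ let
\[
\mc K_t(f,g)=\sum_x\Cov\big(\tau_xf(\eta(t)),\,g(\eta(0))\big)-\chi\tilde f'\tilde g' .
\]
The current correlation matrix and the Green--Kubo matrix are
\begin{equation}\label{GK}
\mathbf K_{aa'}(t)=-\tfrac12\big(\mc K_t(j_a,j^*_{a'})+\mc K_t(j_{a'},j^*_a)\big),\qquad D=D^0+\frac1\chi\int_0^\infty\mathbf K(t)\,dt .
\end{equation}
For exclusion processes $j^*=-j$ and $J(\varrho)=\varrho(1-\varrho)\mathbf m$, up to discrete gradients in $j$ which do not contribute to $\mc K_t$. Let
\[
G_t(x)=\frac{\exp(-x\cdot D^{-1}x/4t)}{(4\pi t)^{d/2}\sqrt{\det D}},\qquad
\mc C_t=\tfrac12\sum_{z\ne0}G_{2t}(z)\,(\eta_0-\rho)(\eta_z-\rho).
\]

\begin{theorem}\label{main}
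Assume $d\ge3$ and (A1)--(A3). The integral in \eqref{GK} converges absolutely, and $D$ is positive definite. For all local $f,g$, as $t\to\infty$,
\begin{equation}\label{tail}
\mc K_t(f,g)=\frac{\chi^2\,\tilde f''\,\tilde g''}{2\,(8\pi t)^{d/2}\sqrt{\det D}}+o(t^{-d/2}).
\end{equation}
In particular
\[
\lim_{t\to\infty}t^{d/2}\,\mathbf K(t)=\chi\,\Theta,\qquad\Theta:=\frac{\chi\;J''\otimes J''}{2\,(8\pi)^{d/2}\sqrt{\det D}} .
\]
If $\tilde f'=0$, then $\|\overline{P_tf}-\tilde f''\,\overline{\mc C_t}\|_{\mc H_1}=o(t^{-d/4})$. If $d=3$ and $\tilde f''=\tilde g''=0$, then
\begin{equation}\label{cubic}
\mc K_t(f,g)=\frac{\chi^3\,\tilde f'''\,\tilde g'''}{18\sqrt3\,(4\pi t)^3\det D}+o(t^{-3}).
\end{equation}
\end{theorem}

\begin{theorem}\label{local}
Under the same assumptions, for all local $f,g$,
\begin{gather*}
\Var(P_tf)=\frac{\chi\,(\tilde f')^2}{(8\pi t)^{d/2}\sqrt{\det D}}+o(t^{-d/2}),\\
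\sup_{x\in\Z^d}\Big|\Cov\big(\tau_xf(\eta(t)),\,g(\eta(0))\big)-\chi\tilde f'\tilde g'\,G_t(x-vt)\Big|=o(t^{-d/2}).
\end{gather*}
\end{theorem}

Let $S(x,t)=\chi^{-1}\Cov(\eta_x(t),\eta_0(0))$. For an exclusion process, $S(\cdot,t)$ is the law of a second class particle. Theorem \ref{local} with $f=g=\eta_0$ is its local limit theorem.

\begin{corollary}\label{cor}
The matrix $\Sigma(t)=\sum_x(x-vt)^{\otimes2}S(x,t)$ equals $2Dt-(8\Theta+o(1))\sqrt t$ if $d=3$, and $2Dt-(2\Theta+o(1))\log t$ if $d=4$.
\end{corollary}

\section{Decomposition of the correlation fields}\label{s3}

\subsection{Consequences of transience}
For $\theta\in\R^d$ and $x\in B$ let
\[
Z_\theta(B)=\sum_{y\in B}e^{\theta\cdot y},\qquad\pi_\theta(B,x)=\frac{e^{\theta\cdot x}}{Z_\theta(B)} .
\]
The next two lemmas are proved in Appendix \ref{aA}.

\begin{lemma}\label{hardy}
There is $C$ such that, for $|\theta|\le1$, $z\ne0$ and rapid $g$,
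\[
\sum_{(B,x):\;x,\,x+z\in B}\pi_\theta(B,x)\,g[B]^2\le C\,\mc E(g).
\]
\end{lemma}

Let $\mc P_K$ be the family of sets with at most $K$ points, two of which are within distance $K$. Let $g^{(n)}(x_1,\dots,x_n)$ equal $g[\{x_1,\dots,x_n\}]$ if the $x_i$ are distinct, and $0$ otherwise. The case $\theta=0$ gives
\begin{equation}\label{contact}
\|g\mathbf 1_{\mc P_K}\|^2\le C_K\,\mc E(g),\qquad\sum_x|\nabla g^{(n)}(x)|^2\le C_n\,\mc E(g),
\end{equation}
where $\nabla$ is the discrete gradient in all variables. The second bound follows from the first, since a set which is one step away from a coincidence contains two neighbouring points.

Given $\theta_1,\theta_2$ with $|\theta_i|\le\vartheta\le1$, we attach to each admissible triple the number
\[
\pi=\pi(A,E',E)=\sum_{i=1,2}\frac{Z_{\theta_i}(E\cup E')}{Z_{\theta_i}(A\cup E\cup E')}\le2 .
\]
Since $\diam(E\cup E')\le R$, we have, up to multiplicative constants,
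\begin{equation}\label{comp}
\pi\asymp\sum_i\pi_{\theta_i}(AE,x)\asymp\sum_i\pi_{\theta_i}(AE',x'),\qquad x\in E,\ x'\in E'.
\end{equation}

\begin{lemma}\label{coll}
Let $\mu$ be a translation invariant function of admissible triples with $|\mu|\le\pi$. Assume that $\mu$ changes by at most $\vartheta\pi$ when a singleton $E$ or $E'$ is replaced by another singleton, the triple remaining admissible. Then, for rapid $f,g$,
\[
\Big|\sum_{|E|+|E'|\ge3}\ell(E',E)\,\mu\;g[AE']f[AE]\Big|^2\le C\big(\mc E(f)+\vartheta^2\|f\|^2\big)\big(\mc E(g)+\vartheta^2\|g\|^2\big),
\]
where the sum is over admissible triples and $C$ does not depend on $\mu,\theta_1,\theta_2,\vartheta$.
\end{lemma}

For $r\in\mc F$ let $\|r\|_{-1}=\sup\{\la r,g\ra_1:g\in\mc F,\ \mc E(g)\le1\}$. This is finite by \eqref{contact}. For exclusion processes the following statement goes back to \cite{LY,LOV}. We prove it in Appendix \ref{aB}.

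\begin{proposition}\label{FD}
For every $\delta>0$ there is $h=h^\delta\in\mc F^d$ such that $\|w_a^*+L^*h_a\|_{-1}\le\delta$ for $1\le a\le d$.
\end{proposition}

By \eqref{coer}, $\mc E(h_a^\delta-h_a^{\delta'})^{1/2}\le(\delta+\delta')/c_0$. Hence there is a symmetric matrix $\hat D$ with
\begin{equation}\label{Dhat}
\hat D_{aa'}=D^0_{aa'}-\tfrac12\big(\la h^\delta_a,w_{a'}\ra_1+\la h^\delta_{a'},w_a\ra_1\big)+O(\delta).
\end{equation}
We shall see in Section \ref{s5} that $\hat D=D$.

\subsection{The fields}
Let $n\ge1+\iota$. Let $V_n=(\R^d)^n$ if $\iota=0$. If $\iota=1$, let $V_n$ be the quotient of $(\R^d)^n$ by simultaneous translations, with coordinates $u_i-u_n$, $i<n$. Its dimension is $d_n=d(n-\iota)$. Let $\mc T_n$ be the space of functions in $C_c^\infty(V_n)$ which vanish near the diagonals $\{u_i=u_{i'}\}$.

For $\Phi\in\mc T_n$, $\e>0$, $b\in\R^d$ and centered local functions $\phi_1,\dots,\phi_n$, define the \emph{correlation field}
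\[
\mc Y(\Phi;\phi_1,\dots,\phi_n)=\e^{d_n/2}\sum_{x\in(\Z^d)^n}\Phi\big(\e(x_1+b),\dots,\e(x_n+b)\big)\prod_{i=1}^n\tau_{x_i}\phi_i .
\]
This sum is over all $x$ and is understood coefficient by coefficient. We write $\mc Y(\Phi)$ if all the $\phi_i$ equal $\xi_0$, and $\mc Y_i(\Phi;\phi)$ if $\phi_i=\phi$ and the others equal $\xi_0$.

For small $\e$ the factors have distant supports. So the field is a finitely supported element of $\mc H_\iota$, and $L^*$ acts on it by the Leibniz rule. Its norm is $O(1)$: it suffices to check this for $\phi_i=\xi_{E_i}$, and then the map $x\mapsto\bigcup_i(E_i+x_i)$ is at most $n!$ to one.

Put $\mc N(g)^2=\|g\|^2+\e^{-2}\mc E(g)$. We say that $X_\e$ is \emph{negligible} if $|\la X_\e,g\ra|\le o(1)\mc N(g)$ as $\e\to0$, uniformly in $b$ and in rapid $g$. A term of norm $o(1)$ is negligible. By \eqref{contact},
\begin{equation}\label{negl}
\text{a field is negligible if one of the $\phi_i$ contains only degrees }\ge2 .
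\end{equation}
For this, $\Phi$ may depend on $\e$, as long as it is uniformly bounded and supported in a fixed compact set away from the diagonals. The next lemma improves \eqref{negl} by a factor $\e$.

\begin{lemma}\label{BG}
Let $\Phi\in\mc T_n$. There is $C_\Phi$ such that, for every local $r$ containing only degrees $\ge2$,
\[
\big|\la\e^{-1}\mc Y_i(\Phi;r),g\ra\big|\le\big(C_\Phi\|\bar r\|_{-1}+o(1)\big)\,\mc N(g),
\]
uniformly in $b$ and $g$. The constant $C_\Phi$ does not depend on $r$.
\end{lemma}

\begin{proof}
Take $i=1$. Choose $\lambda_0>0$ such that the points $u_1,\dots,u_n$ are at mutual distances at least $8\lambda_0$ on the support of $\Phi$, and let $\lambda=\lambda_0/\e$. For $|E|\ge2$ and $\diam E\le\lambda+1$, let $m_E$ be the barycenter of $E$ and
\[
H[E]=\e^{d_n/2}\sum_x\Phi\big(\e(x_1+m_E+b),\e(x_2+b),\dots\big)\;g\big[(E+x_1)\,x_2\cdots x_n\big],
\]
where $x$ is taken modulo translations if $\iota=1$. Let $H[E]=0$ for the other sets. For both values of $\iota$, $H$ is translation invariant, so $H\in\mc F$. Removing $m_E$ changes $\Phi$ by $O(\e)$ when $r[E]\ne0$. By \eqref{negl},
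\begin{equation}\label{BG1}
\la\e^{-1}\mc Y_1(\Phi;r),g\ra=\e^{-1}\la\bar r,H\ra_1+o(1)\mc N(g).
\end{equation}

The sum defining $H[E]$ has $O(\e^{-d_n})$ nonzero terms. In each of them, the argument of $g$ determines $E+x_1$ and $\{x_2,\dots,x_n\}$. The Cauchy--Schwarz inequality gives $\|H\|_{\mc H_1}\le C_\Phi\|g\|$. A nearest neighbour move of a point of $E$ is also such a move for the argument of $g$. It shifts $m_E$ by $1/|E|$, and there are at most $2d|E|$ moves. Hence the moves between sets of diameter at most $\lambda+1$ contribute at most $C_\Phi(\mc E(g)+\e^2\|g\|^2)$ to $\mc E(H)$.

Let $\zeta[E]=\min\{1,(2-2\diam E/\lambda)_+\}$. For a move between $E$ and $E'$ with $\diam E\le\diam E'$, write
\[
(\zeta H)[E]-(\zeta H)[E']=\zeta[E]\,\big(H[E]-H[E']\big)+\big(\zeta[E]-\zeta[E']\big)H[E'].
\]
At most two moves decrease the diameter of a given set $E'$. Indeed, in a coordinate which realizes the diameter, such a move must shift a unique extreme point inwards. Therefore $\mc E(\zeta H)\le C_\Phi\e^2\mc N(g)^2$. For small $\e$ we have $\zeta=1$ on the support of $\bar r$, so $|\la\bar r,H\ra_1|\le\|\bar r\|_{-1}\mc E(\zeta H)^{1/2}$. We conclude by \eqref{BG1}.
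\end{proof}

\subsection{The closed equation}
Let $\nabla_i$ be the gradient in $u_i$, with components $\partial_{i,a}$, and let $\hat\Delta=\sum_i\nabla_i\cdot\hat D\nabla_i$. With $h=h^\delta$ from Proposition \ref{FD}, the corrected field is
\[
\mc Y^\delta(\Phi)=\mc Y(\Phi)+\e\sum_{i,a}\mc Y_i(\partial_{i,a}\Phi;h_a).
\]

\begin{proposition}\label{closed}
The matrix $\hat D$ is positive definite. For $\Phi\in\mc T_n$ and $\delta>0$, as $\e\to0$,
\begin{equation}\label{closedeq}
\Big|\big\la\e^{-2}(L^*+v\cdot\nabla_b)\mc Y^\delta(\Phi)-\mc Y(\hat\Delta\Phi),\,g\big\ra\Big|\le\big(C_\Phi\delta+o(1)\big)\,\mc N(g),
\end{equation}
uniformly in $b$ and in rapid $g$.
\end{proposition}

\begin{proof}
We write $\simeq$ for equality up to negligible terms. In each variable we use
\[
L^*\sum_y\varphi(y)\xi_y=\sum_E\xi_E\sum_y\ell(\{y\},E)\,\varphi(y)
\]
and Taylor's formula. The sets $E$ of degree one are treated by \eqref{moments}, and their first order term cancels with $v\cdot\nabla_b$. For the other sets we use \eqref{sumrule}, and \eqref{negl} for the remainder. We get
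\[
\e^{-2}(L^*+v\cdot\nabla_b)\mc Y(\Phi)\simeq\mc Y\Big(\sum_i\nabla_i\cdot D^0\nabla_i\Phi\Big)+\e^{-1}\sum_{i,a}\mc Y_i(\partial_{i,a}\Phi;w_a^*).
\]
In the corrector, $\nabla_b$ produces a factor $\e$. So does $L^*$ acting on a factor $\xi_0$, by \eqref{continuity} for $L^*$ and a summation by parts. These terms still contain $h_a$, so they are negligible by \eqref{negl}. Hence
\[
\e^{-2}(L^*+v\cdot\nabla_b)\mc Y^\delta(\Phi)\simeq\mc Y\Big(\sum_i\nabla_i\cdot D^0\nabla_i\Phi\Big)+\e^{-1}\sum_{i,a}\mc Y_i(\partial_{i,a}\Phi;w_a^*+L^*h_a).
\]
Decompose the local function $w^*_a+L^*h_a$ as $r_a+\sum_y\beta_a(y)\xi_y$, where $r_a$ contains only degrees $\ge2$. Then $\|\bar r_a\|_{-1}\le\delta$, and Lemma \ref{BG} applies to $r_a$. Moreover $\beta_a(y)=\sum_Eh_a[E]\,\ell(E,\{y\})$, so that
\[
\sum_y\beta_a(y)=0,\qquad\sum_yy\,\beta_a(y)=\la h_a,w\ra_1 .
\]
The part of degree one therefore equals $-\sum_{i,a,a'}\la h_a,w_{a'}\ra_1\,\mc Y(\partial_{i,a}\partial_{i,a'}\Phi)$, up to a term of norm $O(\e)$. With \eqref{Dhat}, this proves \eqref{closedeq}.

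Now take $\iota=0$, $n=1$ and $g=\mc Y^\delta(\Phi)$. Choose $b$ maximizing the periodic function $\|g\|^2$, so that $\la\nabla_bg,g\ra=0$. Let $X^2=\e^{-2}\mc E(g)$. The part of degree one shows that $X^2\ge\int\nabla\Phi\cdot\nabla\Phi-o(1)$. By \eqref{coer} and \eqref{closedeq},
\[
c_0X^2\le\int\nabla\Phi\cdot\hat D\nabla\Phi+\big(C_\Phi\delta+o(1)\big)(1+X^2).
\]
Letting $\e\to0$ and then $\delta\to0$, we obtain $\int\nabla\Phi\cdot(\hat D-c_0)\nabla\Phi\ge0$ for all $\Phi$. Thus $\hat D\ge c_0$.
\end{proof}

\section{Tightness}\label{s4}

\subsection{A weighted energy estimate}

\begin{proposition}\label{energy}
There are $\kappa\in(0,1]$ and $C$ with the following property. Let $|\theta_1|,|\theta_2|\le\vartheta\le1$, with $\theta_2=-\theta_1$ if $\iota=1$, and let $\psi=(Z_{\theta_1}Z_{\theta_2})^\kappa$. Then, for rapid $f$,
\[
\la\psi^2f,Lf\ra\le-\tfrac{c_0}2\,\mc E(\psi f)+\big(C\vartheta^2-\kappa(\theta_1+\theta_2)\cdot v\big)\|\psi f\|^2 .
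\]
\end{proposition}

\begin{proof}
The constants below do not depend on $\kappa\in(0,1]$. Let $F=\psi f$. By \eqref{form},
\[
\la\psi^2f,Lf\ra=\la F,LF\ra+\sum\ell(E',E)\,\mu\;F[AE']F[AE],\qquad\mu=\frac{\psi(AE')}{\psi(AE)}-1 .
\]
We have $|\log Z_{\theta_i}(AE')-\log Z_{\theta_i}(AE)|\le C\pi$. Moving a singleton $E$ or $E'$ changes the corresponding logarithm by at most $C\vartheta\pi$. So Lemma \ref{coll} applies to $\mu/(C\kappa)$, and the terms with $|E|+|E'|\ge3$ contribute at most
\begin{equation}\label{err}
C\kappa\big(\mc E(F)+\vartheta^2\|F\|^2\big).
\end{equation}

In the remaining terms $E'=\{x\}$, $E=\{x+z\}$ and $\ell(E',E)=k(z)$. Since
\[
\frac{Z_\theta(A(x+z))}{Z_\theta(Ax)}=1+\pi_\theta(Ax,x)\,(e^{\theta\cdot z}-1),
\]
we have $\mu=-\kappa\sum_i\pi_{\theta_i}(Ax,x)\,\theta_i\cdot z+O(\kappa\vartheta^2\pi)$. We make three modifications in turn. We replace $F[A(x+z)]$ by $F[Ax]$, using the Cauchy--Schwarz inequality and \eqref{coer}. We drop the remainder in $\mu$. We remove the constraint $x+z\notin A$, using Lemma \ref{hardy}. By \eqref{comp} and $\sum_{x\in B}\pi_\theta(B,x)=1$, each modification costs at most \eqref{err}. What is left is
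\[
-\kappa\sum_BF[B]^2\sum_i\sum_{x\in B}\pi_{\theta_i}(B,x)\sum_zk(z)\,\theta_i\cdot z=-\kappa(\theta_1+\theta_2)\cdot v\,\|F\|^2 .
\]
We conclude by \eqref{coer}, choosing $\kappa$ so small that $C\kappa\le c_0/2$.
\end{proof}

From now on $\kappa$ is fixed. Let $\psi_*(B)=|B|^{2\kappa}$, $\|f\|_*=\|\psi_*f\|$ and $\mc E_*(f)=\mc E(\psi_*f)\ge\mc E(f)$. For a local $f$, the case $\vartheta=0$ gives
\begin{equation}\label{dissip}
\tfrac d{dt}\|f_t\|_*^2\le-c_0\,\mc E_*(f_t).
\end{equation}

\subsection{Tightness in space}

\begin{lemma}\label{space}
Let $f$ be local, $\alpha>0$ and $M(t)=\max\{1,\sup_{1\le s\le t}s^\alpha\|f_s\|_*\}$. There is $C=C(f,\alpha)$ such that
\[
\big\|e^{\kappa r_t/\sqrt t}f_t\big\|\le C\,t^{-\alpha}M(t),\qquad t\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\theta_1=\pm e_a/\sqrt t$, $\theta_2=(-1)^\iota\theta_1$ and
\[
\psi_t(B)=\prod_{i=1,2}\Big(\sum_{x\in B}e^{\theta_i\cdot(x+vt)}\Big)^\kappa .
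\]
The entropy of the probability $\pi_\theta(B,\cdot)$ is at most $\log|B|$, which means that
\[
\sum_{x\in B}\pi_\theta(B,x)\,\theta\cdot(x+vt)\ge\log\Big(\frac1{|B|}\sum_{x\in B}e^{\theta\cdot(x+vt)}\Big).
\]
It follows that $\partial_t\log\psi_t\le\kappa(\theta_1+\theta_2)\cdot v-\frac1{2t}\log(\psi_t/\psi_*)$. Let $Y(t)=\|\psi_tf_t\|^2$. Since $\psi_t$ is a constant multiple of the weight in Proposition \ref{energy}, the terms containing $v$ cancel and
\[
tY'(t)\le\sum_Bf_t[B]^2\,\psi_t^2\,\Big(C-\log\frac{\psi_t}{\psi_*}\Big)\le-(2\alpha+1)Y(t)+C'\|f_t\|_*^2 .
\]
The last step uses $\sup_{u>0}u^2(C+2\alpha+1-\log u)<\infty$. Thus $(t^{2\alpha+1}Y)'\le C'M(t)^2$, and $t^{2\alpha}Y(t)\le Y(1)+C'M(t)^2$. For each $B$, one of the $2d$ choices of $\theta_1$ gives $\psi_t(B)\ge e^{\kappa r_t(B)/\sqrt t}$.
\end{proof}

\subsection{Tightness in the degree}

\begin{lemma}\label{degree}
For $t\ge1$, $K\ge1$ and rapid $g$,
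\[
\|g\mathbf 1_{|B|>K}\|_*^2\le CK^{-1/2}\Big(\|g\|_*^2+t\,\mc E_*(g)+\big\|e^{\kappa r_t/\sqrt t}g\big\|^2\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $g$ has a single degree $n>K$. Let $\lambda=\lceil n^{1/4}\sqrt t\,\rceil$ and $z=(\lambda+1)e_1$. If $\diam B\le\lambda$ and $x\in B$, let $B'$ be obtained by moving $x$ to $x+z$. Then $x+z$ is the unique point of $B'$ with largest first coordinate, so $(B,x)\mapsto B'$ is injective. Summing $g[B]^2\le2g[B']^2+2(g[B]-g[B'])^2$ over $(B,x)$ and using \eqref{coer}, we get
\[
n\sum_{\diam B\le\lambda}g[B]^2\le2\|g\|^2+2\mc E_z(g)\le2\|g\|^2+Cn^{1/2}\,t\,\mc E(g).
\]
If $\diam B>\lambda$, then $r_t(B)\ge\lambda/2$, and so $\psi_*(B)^2=n^{4\kappa}\le Cn^{-1/2}e^{2\kappa r_t(B)/\sqrt t}$.
\end{proof}

\section{Characterization of limit points}\label{s5}

\subsection{The limit profile}
The operator $\hat\Delta$ is elliptic on $V_n$, with constant coefficients. Let $\Gamma_n(t,\cdot)$ be its heat kernel. Define $\mc G^n_t\in\mc H_\iota$, of degree $n$, by
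\[
\mc G^n_t[\{x_1,\dots,x_n\}]=\Gamma_n(t,x_1+vt,\dots,x_n+vt).
\]

\begin{proposition}\label{profile}
Let $(\iota,m)$ be $(0,1)$ or $(1,2)$, or let $d=3$ and $(\iota,m)=(1,3)$. Let $f$ be local with $\tilde f^{(n)}=0$ for $1\le n<m$. Then
\[
\big\|f_t-\chi^{m/2}\tilde f^{(m)}\,\mc G^m_t\big\|=o(t^{-d_m/4}).
\]
\end{proposition}

\begin{proof}
Let $\alpha=d_m/4$, let $M$ be as in Lemma \ref{space}, and put
\[
M_\infty=\lim_{t\to\infty}M(t)\in[1,\infty],\qquad q=\chi^{m/2}\tilde f^{(m)}/M_\infty .
\]
If $\iota=1$, then $f_t$ vanishes on singletons by \eqref{charge}. So only the degrees $n\ge1+\iota$ occur.

\emph{Step 1: rescaling.} Let $\e=t^{-1/2}$ and $g_s=t^\alpha f_{st}/M(t)$ for $\e^2\le s\le1$. By \eqref{dissip} and Lemma \ref{space},
\begin{equation}\label{bounds}
\|g_s\|_*^2+\big\|e^{\kappa\e r_{st}/\sqrt s}g_s\big\|^2+\e^{-2}\int_s^1\mc E_*(g_\sigma)\,d\sigma\le Cs^{-2\alpha}.
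\end{equation}
Let $U^\e_n(s)$ be the function on $V_n$ equal to $\e^{-d_n/2}g_s^{(n)}(x)$ on the cube of side $\e$ centered at $(\e(x_i+vst))_i$. Then $\|U_n^\e(s)\|_{\mathbb L^2}^2=n!\,\|g_s\mathbf 1_{|B|=n}\|^2$, and
\begin{equation}\label{exp}
\big\|e^{\kappa|u|/\sqrt s}\,U_n^\e(s)\big\|_{\mathbb L^2}\le C_n\,s^{-\alpha}.
\end{equation}
By \eqref{contact}, the difference quotients of $U^\e_n$ of mesh $\e$ are bounded in $\mathbb L^2([s_0,1]\times V_n)$ for every $s_0>0$. By \eqref{charge},
\begin{equation}\label{mass}
\int U_n^\e(s)=\e^{(d_n-d_m)/2}\,\frac{\chi^{n/2}\tilde f^{(n)}}{M(t)}\;\longrightarrow\;q\,\mathbf 1_{n=m}.
\end{equation}

\emph{Step 2: the equation.} Let $\Phi\in\mc T_n$ and take $b=vst$ in the correlation fields. Then
\[
\tfrac d{ds}\la\mc Y^\delta(\Phi),g_s\ra=\e^{-2}\big\la(L^*+v\cdot\nabla_b)\mc Y^\delta(\Phi),g_s\big\ra .
\]
Both $\la\mc Y^\delta(\Phi),g_s\ra$ and $\la\mc Y(\Phi),g_s\ra$ equal $\int\Phi\,U_n^\e(s)+o(1)$. We integrate in $s$, use \eqref{closedeq} and \eqref{bounds}, and let $\e\to0$ and then $\delta\to0$. Uniformly in $s,s'\in[s_0,1]$,
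\begin{equation}\label{weak}
\int\Phi\,\big(U_n^\e(s')-U_n^\e(s)\big)-\int_s^{s'}\!\!\int\hat\Delta\Phi\;U^\e_n(\sigma)\,d\sigma\;\longrightarrow\;0 .
\end{equation}
The space $\mc T_n$ is dense in $\mathbb L^2(V_n)$. By the Arzel\`a--Ascoli theorem and a diagonal argument, every sequence $t\to\infty$ has a subsequence along which $U_n^\e(s)$ converges weakly to some $U_n(s)$, for all $n$ and all $s\in(0,1]$. The limit is weakly continuous in $s$, belongs to $\mathbb L^2([s_0,1];H^1)$, and satisfies \eqref{exp}. By \eqref{exp} and \eqref{mass}, $\int U_n(s)=q\mathbf 1_{n=m}$.

The convergence is strong in $\mathbb L^2([s_0,1]\times V_n)$. Indeed, mollifying in space at scale $\gamma$ changes $U_n^\e$ by $O(\gamma+\e)$ in this norm. The mollified functions converge pointwise and boundedly, and their tails are uniformly small by \eqref{exp}.

The diagonals have codimension $d\ge3$, so $\mc T_n$ is dense in $H^1(V_n)$. Hence \eqref{weak} shows that $U_n$ is a finite energy solution of $\partial_sU=\hat\Delta U$ on the whole of $V_n$. Therefore
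\[
U_n(s',u)=\int\Gamma_n(s'-s,u-u')\,U_n(s,u')\,du',\qquad0<s<s'\le1 .
\]

\emph{Step 3: the initial condition.} Fix $s'$ and let $s\to0$ in this formula. By \eqref{exp}, replacing $u-u'$ by $u$ creates an error of at most
\[
C\int|u'|\,|U_n(s,u')|\,du'\le C\,s^{1/2+d_n/4-\alpha},
\]
which tends to $0$ if $n\ge m$. The only other case is $\iota=1$, $n=2$, $m=3$, $d=3$. Then $U_2$ is even, so the linear term of the Taylor expansion integrates to zero. The error is at most $Cs^{1+3/4-3/2}$, which also tends to $0$. In all cases
\[
U_n(s)=q\,\mathbf 1_{n=m}\,\Gamma_m(s).
\]
The limit does not depend on the subsequence, so the whole family converges.

\emph{Step 4: convergence at $s=1$.} Strong convergence in each degree, Lemma \ref{degree} and \eqref{bounds} give
\[
\int_{s_0}^1\|g_s\|_*^2\,ds\;\longrightarrow\;\frac{m^{4\kappa}q^2}{m!}\int_{s_0}^1\|\Gamma_m(s)\|^2_{\mathbb L^2}\,ds .
\]
By \eqref{dissip}, $\|g_s\|_*$ is nonincreasing. Dividing by $1-s_0$ and letting $s_0\to1$, we find
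\begin{equation}\label{limsup}
\limsup_{t\to\infty}\|g_1\|_*^2\le\frac{m^{4\kappa}q^2}{m!}\,\|\Gamma_m(1)\|_{\mathbb L^2}^2 .
\end{equation}
Suppose that $M_\infty=\infty$. Then $q=0$. But there are arbitrarily large $t$ with $M(t)=t^\alpha\|f_t\|_*$, that is, with $\|g_1\|_*=1$. This contradicts \eqref{limsup}, so $M_\infty<\infty$.

The weak limit of $U_m^\e(1)$ already accounts for the right side of \eqref{limsup}. Hence $U_m^\e(1)\to q\Gamma_m(1)$ strongly, and $\|g_1\mathbf 1_{|B|\ne m}\|\to0$. Multiplying by $t^{-\alpha}M(t)$ gives the claim.
\end{proof}

\subsection{The diffusion matrix}
Proposition \ref{profile} with $(\iota,m)=(1,2)$, for $L$ and for $L^*$, shows that $P_tw_a$ and $P_t^*w^*_a$ have norm $O(t^{-d/4})$ in $\mc H_1$. Since $\overline{L\eta_0}=\overline{L^*\eta_0}=0$, the quantity $\mc K_t(f,g)$ is unchanged if we add a multiple of $\eta_0$ to $f$ or to $g$. Thus
\[
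\mc K_t(j_a,j^*_{a'})=\chi\,\la w^*_{a'},P_tw_a\ra_1=\chi\,\la P^*_{t/2}w^*_{a'},P_{t/2}w_a\ra_1=O(t^{-d/2}),
\]
and the integral in \eqref{GK} converges absolutely.

Let $u_T=\int_0^TP_tw_a\,dt\in\mc H_1$. It is rapid, it vanishes on singletons, and $Lu_T=P_Tw_a-w_a$. By \eqref{coer},
\[
c_0\,\mc E(u_T)\le\|w_a\|_{-1}\,\mc E(u_T)^{1/2}+\|u_T\|\,\|P_Tw_a\| .
\]
The last term is $O(T^{-1/2})$, so $\mc E(u_T)$ is bounded. By Proposition \ref{FD}, uniformly in $T$,
\[
\la w^*_{a'},u_T\ra_1=-\la L^*h^\delta_{a'},u_T\ra_1+O(\delta)=\la h^\delta_{a'},w_a-P_Tw_a\ra_1+O(\delta).
\]
We let $T\to\infty$, then $\delta\to0$, and compare \eqref{Dhat} with \eqref{GK}. This gives $\hat D=D$, so $D$ is positive definite. Formula \eqref{GK} is unchanged when $L$ is replaced by $L^*$. Hence the adjoint process has the same matrix $D$, and velocity $-v$.

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
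Take $\iota=1$. Then $\Gamma_m(t,u)=\int_{\R^d}\prod_iG_t(u_i+y)\,dy$. In particular $\chi\,\mc G_t^2=\overline{\mc C_t}$, and the statement about $\overline{P_tf}$ is Proposition \ref{profile} with $m=2$.

For \eqref{tail} and \eqref{cubic}, we subtract multiples of $\eta_0$ so that $\tilde f'=\tilde g'=0$. Then $\mc K_t(f,g)=\la\overline{P^*_{t/2}g},\overline{P_{t/2}f}\ra_1$. We apply Proposition \ref{profile} to both factors, with $m=2$ or $m=3$. Since $\int\Gamma_m(t/2,u)^2du=\Gamma_m(t,0)$, we obtain
\[
\mc K_t(f,g)=\frac{\chi^m\tilde f^{(m)}\tilde g^{(m)}}{m!}\int_{\R^d}G_t(y)^m\,dy+o\big(t^{-d(m-1)/2}\big).
\]
The integral equals $m^{-d/2}\big((4\pi t)^d\det D\big)^{-(m-1)/2}$. The limit of $t^{d/2}\mathbf K(t)$ follows because $j$ and $j^*$ have means $J$ and $-J$. For exclusion processes $J''=-2\mathbf m$, which gives \eqref{intro}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
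Proposition \ref{profile} with $(\iota,m)=(0,1)$ states that
\[
P_tf=\tilde f(\rho)+\tilde f'\sum_yG_t(y+vt)\,(\eta_y-\rho)+o(t^{-d/4})\qquad\text{in }\mathbb L^2(\nu_\rho).
\]
This gives the variance. The same expansion holds for $P_t^*g$, with $-v$ in place of $v$. The covariance in the theorem equals $\la P^*_{t/2}g,\tau_xP_{t/2}f\ra_0$. As $\tau_x$ is an isometry, it is
\[
\chi\tilde f'\tilde g'\sum_yG_{t/2}(y-vt/2)\,G_{t/2}(y-x+vt/2)+o(t^{-d/2})
\]
uniformly in $x$. The Riemann sum is $G_t(x-vt)+o(t^{-d/2})$, also uniformly in $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{continuity} and \eqref{charge}, $\sum_xS(x,t)=1$ and $\sum_xx\,S(x,t)=vt$. By \eqref{moments}, $\Sigma'(0)=2D^0$. We insert \eqref{continuity} and its adjoint version in $\partial_t^2S(x,t)=\la L^*\xi_0,P_tL\xi_x\ra_0$ and sum by parts twice. This gives $\Sigma''=2\mathbf K/\chi$. Hence
\[
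\Sigma(t)=2Dt-\frac2\chi\int_0^t\!\!\int_s^\infty\mathbf K(\sigma)\,d\sigma\,ds,
\]
and Theorem \ref{main} applies.
\end{proof}

\appendix

\section{Transience estimates}\label{aA}

\subsection{Proof of Lemma \ref{hardy}}
We use the random paths given by P\'olya's urn, as in \cite{LP}. Choose signs $\varsigma_a$ with $\varsigma_az_a\ge0$. Start an urn with one ball of each of $d$ colours. Let $\gamma_0=z$, and let $\gamma_{l+1}=\gamma_l+\varsigma_ae_a$ if colour $a$ is drawn. The path is self-avoiding and never visits $0$. The point $\gamma_l$ is uniform on a set of $N_l=\binom{l+d-1}{d-1}$ sites, and these sets are disjoint for different $l$. Since $d\ge3$, $\sum_lN_l^{-1}<\infty$.

Let $x,x+z\in B$. Put $B_0=B$, and obtain $B_{l+1}$ from $B_l$ by transposing the sites $x+\gamma_l$ and $x+\gamma_{l+1}$. Then $B_l$ contains $x$ and $x+\gamma_l$. So $\diam B_l\to\infty$ and $g[B_l]\to0$. By the Cauchy--Schwarz inequality,
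\[
g[B]^2\le C\sum_lN_l\,\big(g[B_{l+1}]-g[B_l]\big)^2\le C\sum_lN_l\,W(A_l,x+\gamma_l).
\]
Here $A_l=B_l\setminus\{x+\gamma_l\}$. For $y\notin A$, $W(A,y)$ is the sum of $(g[Ay]-g[Ay'])^2$ over the nearest neighbours $y'\notin A$ of $y$. For $y\in A$ we set $W(A,y)=0$.

The set $A_l$ is obtained from $B\setminus\{x+z\}$ by moving each point at most one step, and $x$ does not move. Hence $\pi_\theta(B,x)\le e\,\pi_\theta(A_l,x)$. For a fixed path and fixed $l$, the map $(B,x)\mapsto(A_l,x)$ is injective and commutes with translations. We sum over $(B,x)$ and then average over the path. The left side of the lemma is at most
\[
C\sum_{(A,x):\,x\in A}\pi_\theta(A,x)\sum_lN_l\,\mathbb E\,W(A,x+\gamma_l)\le C\sum_{(A,x):\,x\in A}\pi_\theta(A,x)\sum_yW(A,y)\le2C\,\mc E(g),
\]
because $\sum_{x\in A}\pi_\theta(A,x)=1$. \qed

\subsection{Proof of Lemma \ref{coll}}
Call $AE$ \emph{crowded} if some $x\in E$ is within distance $2R$ of another point of $AE$. This is the case if $|E|\ge2$. A pair $(B,x)$ comes from a bounded number of admissible triples with $AE=B$ and $x\in E$. By \eqref{comp} and Lemma \ref{hardy},
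\begin{equation}\label{crowd}
\sum_{AE\text{ crowded}}\pi\,f[AE]^2\le C\mc E(f),\qquad\sum\pi\,f[AE]^2\le C\|f\|^2,
\end{equation}
where the sums are over admissible triples. The same bounds hold for $g[AE']$. By the Cauchy--Schwarz inequality, this settles the terms in which both $AE$ and $AE'$ are known to be crowded. These are the terms with $|E|,|E'|\ge2$, and those in which one set is a singleton and the other is within distance $R$ of $A$.

By symmetry, it remains to treat the terms with $E=\{y\}$, $|E'|\ge2$, and $A$ at distance more than $R$ from $E'$. For such $(A,E')$, the constraint $y\notin A$ holds whenever $\ell(E',\{y\})\ne0$. Let $y_0$ be the first point of $E'$ in lexicographic order. By \eqref{sumrule}, we may subtract from $\mu\,f[Ay]$ its value at $y=y_0$. The difference is at most
\[
C\pi\,\big(|f[Ay]-f[Ay_0]|+\vartheta\,|f[Ay_0]|\big).
\]
By \eqref{coer} and $\pi\le2$, we have $\sum\pi\,(f[Ay]-f[Ay_0])^2\le C\mc E(f)$. Since $AE'$ is crowded, the Cauchy--Schwarz inequality and \eqref{crowd} finish the proof. \qed

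\section{The fluctuation--dissipation equation}\label{aB}

We prove Proposition \ref{FD}. Throughout, $\iota=1$. We use Lemma \ref{coll} with $\vartheta=0$, in which case $\pi\ge2/(|A|+1)$.

\subsection{A sector bound in bounded degree}
We claim that, for $f,g\in\mc F$ of degree at most $n$,
\begin{equation}\label{sector}
|\la g,Lf\ra|\le C_n\,\mc E(f)^{1/2}\mc E(g)^{1/2}.
\end{equation}
For the terms of \eqref{form} with $|E|+|E'|\ge3$, apply Lemma \ref{coll} with $\mu=n^{-1}\mathbf 1_{|A|<n}$. The other terms preserve the degree. In degree $n'\le n$ they add up to
\[
\frac1{n'!}\sum_xg^{(n')}(x)\sum_i\sum_zk(z)\,f^{(n')}(x_1,\dots,x_i+z,\dots,x_{n'}).
\]
This is a convolution on the group $(\Z^d)^{n'}/\Z^d$. Its symbol is $\sum_i\sum_zk(z)e^{\mathrm ip_i\cdot z}$, where $p_{n'}=-\sum_{i<n'}p_i$. By \eqref{moments}, the symbol and its gradient vanish at $p=0$. So it is bounded by a multiple of the symbol of the discrete Laplacian. Plancherel's identity and \eqref{contact} give \eqref{sector}.

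\subsection{Density of the range}
For $\delta>0$ let $\omega(B)=(1-\delta\log|B|)_+$. For $u\in\mc F$, \eqref{form} gives
\[
\la\omega^2u,Lu\ra=\la\omega u,L(\omega u)\ra+\sum\ell(E',E)\,\mu\;u[AE']u[AE],
\]
with $\mu=\omega(AE')\big(\omega(AE')-\omega(AE)\big)$. The function $\mu$ depends only on cardinalities, it vanishes if $|E|=|E'|$, and $|\mu|\le C\delta/(|A|+1)$. By Lemma \ref{coll} and \eqref{coer},
\begin{equation}\label{cut}
\la\omega^2u,Lu\ra\le-c_0\,\mc E(\omega u)+C\delta\,\mc E(u).
\end{equation}

Let $\dot{\mc H}$ be the completion of $\mc F$ for the norm $\mc E^{1/2}$. It is the orthogonal sum of its components of fixed degree, and $\|\cdot\|_{-1}$ is the dual norm. The operator $L$ changes the degree by a bounded amount. So, by \eqref{sector}, $\la g,Lu\ra$ extends continuously to $u\in\dot{\mc H}$ and to $g\in\dot{\mc H}$ of degree at most $n$, for each $n$. Since $\omega$ vanishes in large degrees, \eqref{cut} extends to $u\in\dot{\mc H}$.

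Suppose that $u\in\dot{\mc H}$ is annihilated by $L^*\mc F$. Then $\la g,Lu\ra=0$ for every $g$ of bounded degree, in particular for $g=\omega^2u$. By \eqref{cut}, $c_0\mc E(\omega u)\le C\delta\,\mc E(u)$. Letting $\delta\to0$ gives $u=0$. Thus $L^*\mc F$ is dense in the dual of $\dot{\mc H}$, which contains $-w_a^*$. \qed

\begin{thebibliography}{99}
\bibitem{AW} B. J. Alder and T. E. Wainwright, \emph{Decay of the velocity autocorrelation function}, Phys. Rev. A \textbf{1} (1970).
\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).
\bibitem{BS} M. Bal\'azs and T. Sepp\"al\"ainen, \emph{Order of current variance and diffusivity in the asymmetric simple exclusion process}, Ann. of Math. \textbf{171} (2010).
\bibitem{BBO} G. Basile, C. Bernardin and S. Olla, \emph{Thermal conductivity for a momentum conservative model}, Comm. Math. Phys. \textbf{287} (2009).
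\bibitem{BKS} H. van Beijeren, R. Kutner and H. Spohn, \emph{Excess noise for driven diffusive systems}, Phys. Rev. Lett. \textbf{54} (1985).
\bibitem{BGJ} C. Bernardin, P. Gon\c calves and M. Jara, \emph{3/4-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise}, Arch. Ration. Mech. Anal. \textbf{220} (2016).
\bibitem{BGJS} C. Bernardin, P. Gon\c calves, M. Jara and M. Simon, \emph{Interpolation process between standard diffusion and fractional diffusion}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{54} (2018).
\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli, \emph{Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension}, arXiv:2501.00344.
\bibitem{CLO} C.-C. Chang, C. Landim and S. Olla, \emph{Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$}, Probab. Theory Related Fields \textbf{119} (2001).
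\bibitem{EHL} M. H. Ernst, E. H. Hauge and J. M. J. van Leeuwen, \emph{Asymptotic time behavior of correlation functions}, Phys. Rev. Lett. \textbf{25} (1970).
\bibitem{EMY} R. Esposito, R. Marra and H.-T. Yau, \emph{Diffusive limit of asymmetric simple exclusion}, Rev. Math. Phys. \textbf{6} (1994).
\bibitem{GY} C. Gu and L. Yang, \emph{Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes}, preprint (2025).
\bibitem{JLQY} E. Janvresse, C. Landim, J. Quastel and H.-T. Yau, \emph{Relaxation to equilibrium of conservative dynamics I: zero-range processes}, Ann. Probab. \textbf{27} (1999).
\bibitem{LOV} C. Landim, S. Olla and S. R. S. Varadhan, \emph{On viscosity and fluctuation-dissipation in exclusion processes}, J. Stat. Phys. \textbf{115} (2004).
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, \emph{Superdiffusivity of asymmetric exclusion process in dimensions one and two}, Comm. Math. Phys. \textbf{244} (2004).
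\bibitem{LY} C. Landim and H.-T. Yau, \emph{Fluctuation-dissipation equation of asymmetric simple exclusion processes}, Probab. Theory Related Fields \textbf{108} (1997).
\bibitem{LP} D. A. Levin and Y. Peres, \emph{P\'olya's theorem on random walks via P\'olya's urn}, Amer. Math. Monthly \textbf{117} (2010).
\bibitem{Li} T. M. Liggett, \emph{Interacting particle systems}, Springer, 1985.
\bibitem{M} Q. Moulard, \emph{Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process}, arXiv:2610.18847.
\bibitem{PR} Y. Pomeau and P. R\'esibois, \emph{Time dependent correlation functions and mode-mode coupling theories}, Phys. Rep. \textbf{19} (1975).
\bibitem{QV} J. Quastel and B. Valk\'o, \emph{Diffusivity of lattice gases}, Arch. Ration. Mech. Anal. \textbf{210} (2013).
\bibitem{SVY} S. Sethuraman, S. R. S. Varadhan and H.-T. Yau, \emph{Diffusive limit of a tagged particle in asymmetric simple exclusion processes}, Comm. Pure Appl. Math. \textbf{53} (2000).
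\bibitem{Sp} H. Spohn, \emph{Large scale dynamics of interacting particles}, Springer, 1991.
\bibitem{Y} H.-T. Yau, \emph{$(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process}, Ann. of Math. \textbf{159} (2004).
\end{thebibliography}

\end{document}
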